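\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Weyl asymptotic formulas for the widths of Finsler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The min-max widths of the volume functional obey a Weyl law, and so do their anisotropic versions, but the leading coefficient is in general known only as a limit. We compute it for every reversible Finsler metric on a compact surface: the $p$-th width is asymptotic to $\sqrt{p\,\vol(D^*M)}$, where $\vol(D^*M)$ is the symplectic volume of the unit codisc bundle. For Riemannian metrics this recovers the constant $\sqrt\pi$ of Chodosh and Mantoulidis, without any use of differential equations.

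The proof passes from constant to variable coefficients by cutting the surface into small cells and freezing the metric on each. The constant coefficient problem is solved exactly. All widths of a flat Finsler torus are given by an isoperimetric problem for lattice polygons, and the lower bound is a topological argument with height functions.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The subject of this paper goes back to Gromov's proposal \cite{Gr88,Gr03} to treat the min-max values of volume as a nonlinear spectrum. The Weyl law for this spectrum was proved by Liokumovich, Marques and Neves \cite{LMN}, and De Rosa and Halavati \cite{DH} have recently extended it to anisotropic energies of hypersurfaces. In both works the leading coefficient comes from a limiting argument. Its evaluation is the first open question listed in \cite{LMN}. Here we answer that question in dimension two for every norm. The coefficient is determined by a volume in phase space, as it is for the eigenvalues of an elliptic operator.

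Our passage from constant to variable coefficients is in the spirit of the work of Liu, McDonald, Sukochev and Zanin \cite{LMSZ} on operators on graded Lie groups, which develops a method of Birman and Solomyak \cite{BS}. One first solves the constant coefficient problem, by a tool that does not require diagonalising it. One then cuts the space into small pieces, freezes the coefficients on each, shows that the interaction between pieces is of lower order, and adds up the local contributions. In \cite{LMSZ} the tool for the first step is a zeta function. In our problem there is no operator, and its place is taken by a lattice polygon attached to a system of curves.

\subsection{History of Weyl-type asymptotics for widths}

Let $\omega_p(M)$ be the $p$-th width of a compact Riemannian $n$-manifold by mod $2$ hypersurfaces. Gromov \cite{Gr88} and Guth \cite{Guth} found that it grows like $p^{1/n}$. The theorem of \cite{LMN} states that
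\begin{equation}\label{eq-LMN}
\lim_{p\to\infty}p^{-\frac1n}\omega_p(M)=a_n\,\vol(M)^{\frac{n-1}{n}}
\end{equation}
for a universal constant $a_n$. For cycles of higher codimension the corresponding law is proved in \cite{GL,Staffa,HC}.

Chodosh and Mantoulidis \cite{CM} showed that $a_2=\sqrt\pi$. They proved that the widths of a Riemannian surface are sums of lengths of closed geodesics, and deduced the widths of the round sphere. Their argument relies on the integrability of the sine-Gordon equation, through a theorem of Liu and Wei \cite{LW}. That equation is built on the Euclidean Laplacian and does not describe other norms.

For anisotropic energies, De Rosa and Halavati \cite{DH} define a Weyl constant for each frozen anisotropy as a limit, and extend the resulting law to variable integrands. To our knowledge, this constant had not been evaluated for any non-Euclidean norm.

\subsection{Finsler surfaces}

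Throughout, $M$ is a compact connected smooth surface. It may have a boundary and need not be orientable. We fix an auxiliary Riemannian metric on it.

\begin{definition}
A Finsler metric on $M$ is a Borel function $F$ on $TM$ such that
\begin{enumerate}[{\rm (i)}]
\item each $F_y=F|_{T_yM}$ is a norm; in particular $F_y(-\tau)=F_y(\tau)$;
\item $F$ lies between two positive multiples of the Riemannian norm;
\item the map $y\mapsto F_y$ is continuous at almost every point.
\end{enumerate}
\end{definition}

Let $K_y\subset T_y^*M$ be the unit ball of the dual norm, and let $D^*M$ be the union of these balls. Its symplectic volume is given in local coordinates by
\[
\vol(D^*M)=\int_M|K_y|\,dy,
\]
where $|\cdot|$ is Lebesgue measure. This is $\pi$ times the Holmes--Thompson area.

\subsection{Sweepouts and widths}

Let $\Cc(M)$ be the set of functions of bounded variation on the interior of $M$ with values $\pm1$, equipped with the $L_1$ metric. The jump set $J_u$ of $u\in\Cc(M)$ is rectifiable. If $\tau$ denotes its unit tangent, we put
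\[
L_F(u)=\int_{J_u}F(y,\tau(y))\,d\Hc^1(y).
\]
The quotient $\Zc(M)=\Cc(M)/\{\pm1\}$ is the usual space of null-homologous relative mod $2$ cycles with the flat topology.

A \emph{family} is a continuous map $X\to\Zc(M)$, where $X$ is a cubical subcomplex of a regular subdivision of some cube $[0,1]^D$. Every finite simplicial complex is homeomorphic to such an $X$. Equivalently, a family consists of a double cover $\widetilde X\to X$ and a continuous map $x\mapsto u_x$ from $\widetilde X$ to $\Cc(M)$ with $u_{-x}=-u_x$, where $x\mapsto-x$ is the deck transformation. We write $w\in H^1(X;\Z_2)$ for the class of the double cover, and regard $L_F(u_x)$ as a function on $X$.

\begin{definition}
A family is a $p$-sweepout if $w^p\neq0$. It has no concentration of mass if $\sup_{x,y}\Hc^1(J_{u_x}\cap B(y,r))\to0$ as $r\to0$. The $p$-width is
\[
\omega_p(M,F)=\inf\sup_x L_F(u_x),
\]
the infimum being taken over $p$-sweepouts with no concentration of mass.
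\end{definition}

Our lower bounds do not use the concentration condition, so all results hold with or without it.

\subsection{Main results}

\begin{theorem}\label{thm-main}
For every Finsler metric $F$ on $M$,
\[
\lim_{p\to\infty}p^{-\frac12}\omega_p(M,F)=\Big(\int_M|K_y|\,dy\Big)^{\frac12}=\vol(D^*M)^{\frac12}.
\]
If $y\mapsto F_y$ is H\"older continuous with exponent $s\in(0,1]$, then
\[
\omega_p(M,F)=\sqrt{p\,\vol(D^*M)}+O\big(p^{\frac1{2+2s}}\big).
\]
\end{theorem}

For constant coefficients we obtain every width exactly. Let $\T=\R^2/\Z^2$. By a \emph{lattice polygon} we mean the convex hull $\Delta$ of a nonempty finite subset of $\Z^2$ that is symmetric about the origin; points and segments are allowed. The number $\#\Delta$ of its lattice points is odd. Let $V$ denote mixed area, normalised by $V(K,K)=|K|$, and set
\begin{equation}\label{eq-cp}
c_p(K)=\min\{V(\Delta,K):\ \Delta\text{ is a lattice polygon},\ \#\Delta\geqslant p+1\},\qquad p\geqslant0.
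\end{equation}

\begin{theorem}\label{thm-torus}
Let $F$ be a norm on $\R^2$ with dual unit ball $K$. Then
\[
\omega_p(\T,F)=c_p(K),\qquad p\geqslant1.
\]
\end{theorem}

Several ingredients have precedents. Formula \eqref{eq-cp} is a centrally symmetric version of Hutchings' formula for the ECH capacities of $\T\times K$ \cite{Hut}, although no symplectic topology is used here. The polygon determined by minimal crossing numbers on a torus, and its integrality, are known from work of Thurston \cite{Th} and Schrijver \cite{Sch}; Cossarini and Dehornoy \cite{CD} study it by means of height functions. Upper bounds by polynomial families and lower bounds by cup products are due to Gromov and Guth \cite{Gr88,Gr03,Guth}. Widths of two-dimensional tori are the subject of a recent preprint of Sun \cite{Sun}, and we claim no priority for Theorem \ref{thm-torus} when the norm is Euclidean. The reduction to frozen anisotropies is established in \cite{DH}. We include a short proof of the case we need, since it also gives the remainder.

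The central step is Lemma \ref{lem-vanishing}, which bounds the cup length of a family by the number of lattice points in its polygons. It uses the fact that paths in the plane with independent directions must cross. We make no claim about the constants in dimensions three and higher.

\subsection{Examples}

\begin{example}
If $F$ is Riemannian, then $\vol(D^*M)=\pi\,\mathrm{Area}(M)$. Theorem \ref{thm-main} therefore gives $a_2=\sqrt\pi$ in \eqref{eq-LMN}, independently of \cite{CM}.
\end{example}

\begin{example}
For $F(\tau)=|\tau_1|+|\tau_2|$ we have $K=[-1,1]^2$. Hence a smooth planar domain $\Omega$ has $\omega_p\sim2\sqrt{p|\Omega|}$. On the torus, $V(\Delta,K)$ is the sum of the two side lengths of the bounding rectangle of $\Delta$. Thus
\[
\omega_p(\T,F)=\min\{2(a+b):\ a,b\in\Z_{\geqslant0},\ (2a+1)(2b+1)\geqslant p+1\}.
\]
\end{example}

\begin{example}
Let $F$ be continuous, with unit balls $B_y$ and Busemann--Hausdorff area $A=\int_M\pi|B_y|^{-1}dy$. The inequalities of Mahler and Blaschke--Santal\'o state that $8\leqslant|B_y||K_y|\leqslant\pi^2$, with equality on the right only for ellipses \cite{Schn}. Consequently,
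\[
\frac8\pi A\leqslant\lim_{p\to\infty}\frac{\omega_p(M,F)^2}{p}\leqslant\pi A,
\]
and the right-hand inequality is an equality exactly when $F$ is Riemannian.
\end{example}

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{sec-torus} expresses length on the torus through crossing numbers with closed lines.
\item Section \ref{sec-covers} contains the facts about double covers that we need.
\item Section \ref{sec-constant} treats constant coefficients and proves Theorem \ref{thm-torus}.
\item Section \ref{sec-variable} deduces Theorem \ref{thm-main}.
\item Appendix \ref{app} estimates the numbers $c_p(K)$.
\end{itemize}

\section{Analysis on the torus}\label{sec-torus}

\subsection{Norms and mixed areas}

We identify $\R^2$ with its dual and write $h_A$ for the support function of a compact convex set $A$. A norm with dual unit ball $K$ is thus equal to $h_K$. Mixed area is defined by
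\[
|A+B|=|A|+2V(A,B)+|B|.
\]
It is monotone and Minkowski linear in each argument, and it satisfies Minkowski's inequality $V(A,B)^2\geqslant|A||B|$; see \cite{Schn}.

We call a norm \emph{rational} if
\begin{equation}\label{eq-rational}
F(\tau)=\sum_{\gamma\in\Dc}a_\gamma|\det(\gamma,\tau)|,\qquad a_\gamma>0,
\end{equation}
where $\Dc$ is a finite set of at least two pairwise non-parallel primitive vectors of $\Z^2$. Then $K=\sum_\gamma a_\gamma[-\gamma^\perp,\gamma^\perp]$, where $\gamma^\perp$ is $\gamma$ rotated by a right angle. If $\Delta=-\Delta$ is compact and convex, adding the segment $[-\gamma^\perp,\gamma^\perp]$ increases its area by $4h_\Delta(\gamma)$. Hence
\begin{equation}\label{eq-mixed}
V(\Delta,K)=\sum_{\gamma\in\Dc}2a_\gamma h_\Delta(\gamma).
\end{equation}

\begin{lemma}\label{lem-approx}
For every norm $F$ and every $\epsilon>0$, there is a rational norm $F'$ with $F'\leqslant F\leqslant(1+\epsilon)F'$.
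\end{lemma}
\begin{proof}
Choose a symmetric polygon $K'$ with rational vertices such that $K'\subset K\subset(1+\epsilon)K'$. A symmetric polygon is a sum of segments parallel to its sides, so $F'=h_{K'}$ is rational.
\end{proof}

\subsection{Slicing by closed lines}

For primitive $\gamma\in\Z^2$, the \emph{lines of direction $\gamma$} are the circles
\[
\{y\in\T:\ \det(\gamma,y)=s\},\qquad s\in\R/\Z.
\]
We measure sets of such lines by $ds$. Each line is parametrised as $y_0+t\gamma$ with $t\in\R/\Z$, and we measure its subsets by $dt$. The product of these two measures is Lebesgue measure on $\T$.

A line $\ell$ is \emph{regular} for a Borel function $u:\T\to\{\pm1\}$ if $u|_\ell$ agrees almost everywhere with a step function. We then denote the number of its sign changes by $\nu_u(\ell)$. The slicing theorem for $BV$ functions \cite[Section 3.11]{AFP} states that, for $u\in\Cc(\T)$, almost every line of direction $\gamma$ is regular and
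\begin{equation}\label{eq-slice}
\bar\nu_u(\gamma):=\int\nu_u(\ell)\,ds=\int_{J_u}|\det(\gamma,\tau)|\,d\Hc^1.
\end{equation}
The same identity holds with both sides restricted to an open subset of $\T$. Conversely, $u\in\Cc(\T)$ if almost every line is regular and $\bar\nu_u$ is finite in two independent directions. For the norm \eqref{eq-rational} we obtain the Crofton formula
\begin{equation}\label{eq-crofton}
L_F(u)=\sum_{\gamma\in\Dc}a_\gamma\bar\nu_u(\gamma).
\end{equation}

\subsection{Trigonometric polynomials}

\begin{lemma}\label{lem-trig}
Let $\Delta=-\Delta$ be compact and convex. Let $E$ be the space of real trigonometric polynomials on $\T$ with frequencies in $\Delta\cap\Z^2$.
\begin{enumerate}[{\rm (i)}]
\item The map $f\mapsto\sgn f$ is odd and continuous from $E\setminus\{0\}$ to $\Cc(\T)$, and has no concentration of mass.
\item For every norm $F$ with dual unit ball $K$, we have $L_F(\sgn f)\leqslant V(\Delta,K)$.
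\end{enumerate}
\end{lemma}
\begin{proof}
The zero set of $f\neq0$ is null, which gives continuity in $L_1$. On almost every line of direction $\gamma$, the function $f$ restricts to a nonzero trigonometric polynomial of degree at most $h_\Delta(\gamma)$. It therefore has at most $2h_\Delta(\gamma)$ zeros there.

Applied to the coordinate directions, this shows that $\sgn f\in\Cc(\T)$. By the local form of \eqref{eq-slice}, it also shows that the jump set has length at most $C_\Delta r$ in any square of side $r$. This proves (i). For rational norms, (ii) follows from \eqref{eq-crofton} and \eqref{eq-mixed}. Lemma \ref{lem-approx} gives the general case.
\end{proof}

\section{Double covers}\label{sec-covers}

The following three lemmas are standard. Below, $w$ is a class in first cohomology with $\Z_2$ coefficients.

\begin{lemma}\label{lem-LS}
If $X$ is covered by open sets $U_1,\dots,U_n$ and $w^{p_i}$ vanishes on $U_i$, then $w^{p_1+\dots+p_n}=0$.

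The same holds if $X$ is a simplicial complex, its vertices are divided into $n$ classes, and $w^{p_i}$ vanishes on the full subcomplex spanned by the $i$-th class.
\end{lemma}
\begin{proof}
The class $w^{p_i}$ comes from $H^*(X,U_i)$, so the product comes from $H^*(X,X)=0$. For the second statement, let $U_i$ be the set of points having a positive barycentric coordinate at some vertex of the $i$-th class. It deformation retracts onto the corresponding full subcomplex.
\end{proof}

\begin{lemma}\label{lem-integral}
If $w$ is the reduction of a class in $H^1(X;\Z)$, then $w^2=0$.
\end{lemma}
\begin{proof}
Such a class is pulled back from the circle.
\end{proof}

Let $S^0\subset S^1\subset\dots\subset S^p$ be the standard chain of spheres.

\begin{lemma}\label{lem-diagonal}
For all $p$ and $n$, there is a continuous map $S^p\to(S^p)^n$, odd in each component, whose image lies in the union of the products $S^{q_1}\times\dots\times S^{q_n}$ with $q_1+\dots+q_n\leqslant p$.
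\end{lemma}
\begin{proof}
Give $S^p$ the cell structure with two cells in each dimension. The union in question is the $p$-skeleton of $(S^p)^n$, and the diagonal antipodal map permutes the cells of this product freely. The diagonal embedding induces a map from $\R P^p$ to the quotient complex. Homotope this map into the $p$-skeleton by cellular approximation, and lift the homotopy.
\end{proof}

\section{Widths of metrics with constant coefficients}\label{sec-constant}

In this section we prove the following statement. It contains the lower bound in Theorem \ref{thm-torus}, in the form required for Section \ref{sec-variable}.

\begin{theorem}\label{thm-constant}
Let $F$ be a norm with dual unit ball $K$, let $p\geqslant1$, and let $L<c_p(K)$. For every family $X\to\Zc(\T)$, the set
\[
A=\{x\in X:\ L_F(u_x)\leqslant L\}
\]
has an open neighbourhood on which $w^p$ vanishes.
\end{theorem}

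We will record the signs of $u_x$ along finitely many lines and turn these data into a lattice polygon. The parameter space is then stratified by the number of lattice points. Each stratum contributes at most $2$ to the cup length.

\subsection{The polygon of a signed graph}

\begin{definition}
A signed graph is a finite union $\Gamma\subset\T$ of lines, not all parallel, together with a function $\sigma$ on $\Gamma$ with values $\pm1$. We require that $\sigma$ is a step function on each line and is continuous at every point where two of the lines meet.
\end{definition}

The meeting points are the vertices of $\Gamma$, and the arcs between them are its edges. The graph is connected, because non-parallel lines on $\T$ meet. Let $\nu(e)$ be the number of sign changes on the edge $e$. If $e$ joins $y$ to $y'$, then
\begin{equation}\label{eq-parity}
\sigma(y)\sigma(y')=(-1)^{\nu(e)}.
\end{equation}
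A closed walk $c$ has a homology class $[c]\in\Z^2$ and a weight $\nu(c)$, which is the sum of the weights of its edges. Define
\[
\Delta(\Gamma)=\{\xi\in\R^2:\ 2\langle\xi,[c]\rangle\leqslant\nu(c)\text{ for every closed walk }c\}.
\]
This set contains $0$. It is symmetric, since walks can be reversed, and it is bounded, since $\Gamma$ contains two non-parallel lines. Every closed walk splits into closed walks without repeated vertices, so finitely many of the inequalities suffice. Thus $\Delta(\Gamma)$ is a polygon, possibly degenerate.

Let $\widehat\Gamma\subset\R^2$ be the preimage of $\Gamma$. A \emph{height function of slope $\xi$} is a real function $\theta$ on the vertices of $\widehat\Gamma$ such that
\begin{equation}\label{eq-height}
\theta(y+\gamma)=\theta(y)+2\langle\xi,\gamma\rangle,\qquad\theta(y')-\theta(y)\leqslant\nu(e)
\end{equation}
for all $\gamma\in\Z^2$ and all oriented edges $e$ from $y$ to $y'$.

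\begin{lemma}\label{lem-height}
Every $\xi\in\Delta(\Gamma)$ is the slope of a height function.
\end{lemma}
\begin{proof}
Give an oriented edge $e$ of $\Gamma$, with displacement vector $\vec e\in\R^2$, the cost $\nu(e)-2\langle\xi,\vec e\,\rangle$. Closed walks have nonnegative cost. Hence there is a least cost $\phi(y)$ among walks from a fixed vertex to $y$. Regard $\phi$ as a periodic function and put $\theta(y)=\phi(y)+2\langle\xi,y\rangle$.
\end{proof}

Now let $\xi$ be an extreme point of $\Delta(\Gamma)$. Call a closed walk \emph{tight} if $[c]\neq0$ and $\nu(c)=2\langle\xi,[c]\rangle$. The \emph{core} of $(\Gamma,\xi)$ is the set of vertices of $\widehat\Gamma$ lying over tight walks. The next lemma says that height functions are rigid on the core.

\begin{lemma}\label{lem-rigid}
Let $\xi$ be an extreme point of $\Delta(\Gamma)$.
\begin{enumerate}[{\rm (i)}]
\item The core is nonempty, and any two height functions of slope $\xi$ differ by a constant on it.
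\item If $\theta$ is such a function and $y,y'$ lie in the core, then $\theta(y')-\theta(y)$ is an integer and $(-1)^{\theta(y')-\theta(y)}=\sigma(y)\sigma(y')$.
\item We have $\xi\in\Z^2$. Consequently, $\Delta(\Gamma)$ is a lattice polygon.
\item If $\xi=0$, then height functions of slope $\xi$ are constant on the core.
\end{enumerate}
\end{lemma}
\begin{proof}
At an extreme point, two linearly independent constraints are active. So there are tight walks $c_1,c_2$ with independent classes.

A lift of a tight walk $c$ is a bi-infinite periodic path in $\widehat\Gamma$ which stays at bounded distance from a straight line of direction $[c]$. Two such paths with independent directions meet. Indeed, in a sufficiently large parallelogram with sides in these directions, one path joins a pair of opposite sides and the other joins the other pair. As the paths consist of edges of a plane graph, they share a vertex.

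In particular, every lift of $c_1$ meets every lift of $c_2$, and every lift of a tight walk meets a lift of $c_1$ or of $c_2$. The union of all lifts of tight walks is therefore connected.

Sum the inequalities \eqref{eq-height} over one period of a lift of a tight walk $c$. Both sides of the sum equal $\nu(c)$. Hence $\theta(y')-\theta(y)=\nu(e)$ on every oriented edge of this lift. Together with connectedness and \eqref{eq-parity}, this proves (i) and (ii).

The core is invariant under $\Z^2$. Taking $y'=y+\gamma$ in (ii) shows that $2\langle\xi,\gamma\rangle$ is an even integer for every $\gamma\in\Z^2$, which proves (iii). If $\xi=0$, then all edges of tight walks have weight $0$, and (iv) follows.
\end{proof}

Let $H(\Gamma,\xi)$ be the set of integer-valued functions on the core which are restrictions of height functions of slope $\xi$. By Lemmas \ref{lem-height} and \ref{lem-rigid}, it is nonempty, and $\Z$ acts on it freely and transitively by adding constants. It depends only on the weights $\nu$, so it is unchanged when $\sigma$ is replaced by $-\sigma$.

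For $\theta\in H(\Gamma,\xi)$, exactly one of the two functions $\pm\sigma$ equals $(-1)^\theta$ on the core. We denote it by $\sigma_\theta$. Clearly,
\begin{equation}\label{eq-flip}
\sigma_{\theta+1}=-\sigma_\theta.
\end{equation}

\begin{lemma}\label{lem-restrict}
Let $(\Gamma,\sigma)$ and $(\Gamma',\sigma')$ be signed graphs with $\Gamma\subset\Gamma'$ and $\sigma'|_\Gamma=\pm\sigma$. Then $\Delta(\Gamma')\subset\Delta(\Gamma)$. If the two polygons coincide and $\xi$ is an extreme point, then restriction maps $H(\Gamma',\xi)$ into $H(\Gamma,\xi)$. Moreover, if $\theta'$ restricts to $\theta$, then $\sigma'_{\theta'}$ restricts to $\sigma_\theta$.
\end{lemma}
\begin{proof}
Each edge of $\Gamma$ is a path in $\Gamma'$ of the same total weight. So a closed walk in $\Gamma$ is a closed walk in $\Gamma'$ with the same class and weight, and height functions on $\Gamma'$ restrict to height functions on $\Gamma$. When the polygons coincide, tight walks remain tight, and the core of $\Gamma$ is contained in that of $\Gamma'$. The last assertion can be checked at one vertex of the smaller core, where both signs equal $(-1)^\theta$.
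\end{proof}

\subsection{A vanishing lemma}

Let $\widetilde Y\to Y$ be a double cover of a finite simplicial complex. A \emph{compatible system} on $Y$ assigns a signed graph $(\Gamma_v,\sigma_v)$ to each vertex $v$ of $\widetilde Y$, subject to two conditions:
\begin{enumerate}[{\rm (i)}]
\item $\Gamma_{-v}=\Gamma_v$ and $\sigma_{-v}=-\sigma_v$;
\item for each simplex of $\widetilde Y$, the functions $\sigma_v$ at its vertices fit together and make the union of the corresponding $\Gamma_v$ a signed graph.
\end{enumerate}

\begin{lemma}\label{lem-vanishing}
If $Y$ carries a compatible system with $\#\Delta(\Gamma_v)\leqslant p$ for every $v$, then $w^p=0$ on $Y$.
\end{lemma}
\begin{proof}
Each simplex $S$ of $Y$ determines a graph $\Gamma_S$, the union of the graphs at its vertices, with a sign function defined up to an overall sign. The two choices of sign correspond to the two lifts of $S$ to $\widetilde Y$. If $S\subset S'$, then a lift of $S$ is a face of a lift of $S'$ exactly when the sign functions agree on $\Gamma_S$.

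The simplices of $Y$ are the vertices of its barycentric subdivision. Let $Y_j$ be the full subcomplex of this subdivision spanned by those $S$ with $\#\Delta(\Gamma_S)=j$. By Lemma \ref{lem-restrict}, only odd numbers $j\leqslant p$ occur.

\textbf{Step 1.} We show that $w^2=0$ on $Y_j$. If $S\subset S'$ is an edge of $Y_j$, then $\Delta(\Gamma_{S'})\subset\Delta(\Gamma_S)$ and the two polygons have the same lattice points. By Lemma \ref{lem-rigid} (iii) they are equal. Thus the polygon is constant on each component of $Y_j$.

Fix a component and an extreme point $\xi$ of its polygon. For each vertex $S$ of the component, choose $\theta_S\in H(\Gamma_S,\xi)$. For an edge $S\subset S'$, Lemma \ref{lem-restrict} shows that the difference
\[
\beta(S,S')=\theta_{S'}-\theta_S
\]
is an integer constant on the core of $\Gamma_S$. For $S\subset S'\subset S''$ we have $\beta(S,S'')=\beta(S,S')+\beta(S',S'')$. So $\beta$ is an integral cocycle.

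The sign function $\sigma_{\theta_S}$ selects a lift of $S$. By \eqref{eq-flip} and Lemma \ref{lem-restrict}, the selected lifts of $S$ and $S'$ are incident exactly when $\beta(S,S')$ is even. Hence $\beta$ reduces modulo $2$ to a cocycle representing $w$. Lemma \ref{lem-integral} gives $w^2=0$.

\textbf{Step 2.} We show that $w=0$ on $Y_1$. Here the polygon is $\{0\}$. By Lemma \ref{lem-rigid} (iv), we may take $\theta_S=0$ for all $S$. Then $\beta=0$.

\textbf{Step 3.} Let $2r+1$ be the largest odd number not exceeding $p$. Applying Lemma \ref{lem-LS} to $Y_1,Y_3,\dots,Y_{2r+1}$, we obtain $w^{1+2r}=0$.
\end{proof}

\subsection{From families to signed graphs}

Functions that are close in $L_1$ may have very different numbers of sign changes on a given line. We therefore give each vertex its own lines, and require agreement only where lines cross.

\begin{lemma}\label{lem-select}
Let $F$ be the rational norm \eqref{eq-rational}, with dual unit ball $K$, and let $L\geqslant0$ and $\epsilon>0$. Given a family $X\to\Zc(\T)$, put $A=\{x:L_F(u_x)\leqslant L\}$. Then $A$ has a triangulated neighbourhood $Y$ carrying a compatible system such that
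\[
V(\Delta(\Gamma_v),K)\leqslant L+\epsilon\sum_{\gamma\in\Dc}a_\gamma\qquad\text{for every }v.
\]
\end{lemma}
\begin{proof}
Let $X\subset[0,1]^D$, put $b=3^D$, and let $\delta>0$ be a number to be fixed in Step 2.

\textbf{Step 1.} Subdivide $X$ into small cubes and triangulate them in the standard way, without new vertices. Each vertex has fewer than $b$ neighbours, however fine the subdivision. Let $Y$ be the union of the closed simplices which meet $A$. It is a neighbourhood of $A$. Let $\widetilde Y$ be its preimage in $\widetilde X$, and write $v\sim v'$ if the vertices $v,v'$ of $\widetilde Y$ are equal or adjacent.

Each vertex $v$ of $\widetilde Y$ lies in a simplex containing a point $x$ over $A$. Let $u_v$ be a Borel representative of $u_x$, and make these choices so that $u_{-v}=-u_v$. Then $L_F(u_v)\leqslant L$. By uniform continuity, we may take the subdivision so fine that
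\[
|\{u_v\neq u_{v'}\}|\leqslant\delta\qquad\text{whenever }v\sim v'.
\]
Define
\[
G_v=\Big\{y\in\T:\ \lim_{r\to0}\frac1{2r}\int_{-r}^ru_v(y+t\gamma)\,dt=u_v(y)\text{ for all }\gamma\in\Dc\Big\}.
\]
This is a Borel set of full measure. If $y\in G_v$ lies on a line of direction $\gamma\in\Dc$ that is regular for $u_v$, then the step function of that line is continuous at $y$ and has the value $u_v(y)$ there. Put
\[
Z_v=\bigcup_{v'\sim v}\big((\T\setminus G_{v'})\cup\{u_{v'}\neq u_v\}\big).
\]
We have $Z_{-v}=Z_v$ and $|Z_v|\leqslant b\delta$.

\textbf{Step 2.} For each pair $\{v,-v\}$ and each $\gamma\in\Dc$, we choose a line $\ell=\ell_{v,\gamma}=\ell_{-v,\gamma}$ of direction $\gamma$. The lines are chosen one at a time, all distinct, subject to the following requirements.
\begin{enumerate}[{\rm (a)}]
\item The line $\ell$ is regular for $u_v$, and $\nu_{u_v}(\ell)\leqslant\bar\nu_{u_v}(\gamma)+\epsilon$.
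\item The set $\ell\cap Z_v$ has measure at most $\sqrt\delta$ in $\ell$.
\item If $\ell_{v',\gamma'}$ was chosen earlier, with $v'\sim v$ and $\gamma'\neq\gamma$, then $\ell$ does not meet $\ell_{v',\gamma'}\cap Z_{v'}$.
\end{enumerate}
These requirements are the same for $v$ and for $-v$.

Let $a=\min a_\gamma$ and $m=\max|\det(\gamma,\gamma')|$, with $\gamma,\gamma'\in\Dc$. By \eqref{eq-crofton}, $\bar\nu_{u_v}(\gamma)\leqslant L/a$. Markov's inequality shows that the lines satisfying (a) have measure at least $\epsilon/(L/a+\epsilon)$. By Fubini's theorem and Markov's inequality, the lines violating (b) have measure at most $b\sqrt\delta$.

The map $y\mapsto\det(\gamma,y)$ restricts on a line of direction $\gamma'$ to a covering of $\R/\Z$ of degree $|\det(\gamma,\gamma')|\leqslant m$. In view of (b), each earlier line thus excludes a set of measure at most $m\sqrt\delta$ in (c). At most $b\,\#\Dc$ earlier lines are involved. Hence the choice is always possible, provided that $\delta$ was taken so small that
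\[
b(1+m\,\#\Dc)\sqrt\delta<\frac{\epsilon}{L/a+\epsilon}.
\]

\textbf{Step 3.} Let $\Gamma_v=\bigcup_\gamma\ell_{v,\gamma}$, and give each of its lines the step function of $u_v$. Suppose that $v\sim v'$ and that $y$ is a common point of $\ell_{v,\gamma}$ and an earlier line $\ell_{v',\gamma'}$. Distinct parallel lines are disjoint, so $\gamma\neq\gamma'$, and (c) gives $y\notin Z_{v'}$. It follows that $y\in G_v\cap G_{v'}$ and $u_v(y)=u_{v'}(y)$. Both step functions are therefore continuous at $y$ and agree there. This shows that the system is compatible.

Finally, $\ell_{v,\gamma}$ is a closed walk of class $\gamma$ in $\Gamma_v$. Thus
\[
2h_{\Delta(\Gamma_v)}(\gamma)\leqslant\nu_{u_v}(\ell_{v,\gamma})\leqslant\bar\nu_{u_v}(\gamma)+\epsilon.
\]
Multiply by $a_\gamma$, sum over $\gamma$, and apply \eqref{eq-mixed} and \eqref{eq-crofton}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-constant}]
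We may assume that $L\geqslant0$. Let $F'$ be as in Lemma \ref{lem-approx}, with dual unit ball $K'$. Since $c_p(K')\geqslant c_p(K)/(1+\epsilon)$, we can arrange that $L<c_p(K')$. Replacing $F$ by $F'$ only enlarges $A$. So we may also assume that $F$ is rational.

Apply Lemma \ref{lem-select} with $\epsilon$ so small that $V(\Delta(\Gamma_v),K)<c_p(K)$ for all $v$. Each $\Delta(\Gamma_v)$ is a lattice polygon by Lemma \ref{lem-rigid}, so \eqref{eq-cp} forces $\#\Delta(\Gamma_v)\leqslant p$. By Lemma \ref{lem-vanishing}, $w^p$ vanishes on $Y$, and hence on its interior.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-torus}]
If a family satisfies $\sup_xL_F(u_x)<c_p(K)$, then Theorem \ref{thm-constant} applies with $A=X$ and gives $w^p=0$. Hence $\omega_p\geqslant c_p(K)$.

Conversely, let $\Delta$ attain the minimum in \eqref{eq-cp}. The space $E$ of Lemma \ref{lem-trig} has dimension $\#\Delta\geqslant p+1$. Restrict $f\mapsto\sgn f$ to the unit sphere of a subspace of dimension $p+1$. This is a $p$-sweepout parametrised by $\R P^p$. It has no concentration of mass, and its lengths are at most $V(\Delta,K)=c_p(K)$.
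\end{proof}

\section{Proof of the Weyl asymptotic theorem}\label{sec-variable}

Take a smooth triangulation of $M$ and divide each triangle into three quadrilaterals. This presents $M$ as a union of finitely many smoothly embedded copies of $[0,1]^2$ with disjoint interiors. Divide each copy into $N^2$ equal squares. We obtain embeddings
\[
\psi_i:[0,1]^2\to M,\qquad1\leqslant i\leqslant n,
\]
whose open images $Q_i$ are disjoint and cover $M$ up to the cell boundaries. In this section, $C$ denotes constants depending only on $M$, $F$ and the quadrilaterals. We have $n\leqslant CN^2$, and the cell boundaries have total $F$-length at most $CN$.

For $y\in(0,1)^2$, let $K_i(y)$ be the dual unit ball of the norm $(\psi_i^*F)_y$. Let $K_i^-$ be the intersection of these sets over $y$, and let $K_i^+$ be the closed convex hull of their union. The frozen norms $F_i^\pm=h_{K_i^\pm}$ satisfy
\begin{equation}\label{eq-frozen}
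F_i^-\leqslant\psi_i^*F\leqslant F_i^+\qquad\text{on }(0,1)^2.
\end{equation}
Each $K_i^\pm$ contains the disc of radius $1/(CN)$ about the origin and is contained in the disc of radius $C/N$. Put
\[
\Sigma_N^\pm=\sum_{i=1}^n|K_i^\pm|.
\]

\begin{theorem}\label{thm-patch}
For all $p,N\geqslant1$,
\[
\sqrt{p\,\Sigma_N^-}-CN\leqslant\omega_p(M,F)\leqslant\sqrt{p\,\Sigma_N^+}+CN.
\]
\end{theorem}

Thus the squares of the local constants add up, and the cuts cost an amount independent of $p$. This is the counterpart of the summation rule for pairwise orthogonal operators in \cite{LMSZ}. The two inequalities are Lemmas \ref{lem-lower} and \ref{lem-upper} below.

\subsection{The lower and upper estimates}

\begin{lemma}\label{lem-lower}
Every $p$-sweepout of $M$ satisfies $\sup_xL_F(u_x)\geqslant\sqrt{p\,\Sigma_N^-}-CN$.
\end{lemma}
\begin{proof}
Let $u_x^i$ be the periodic extension of $u_x\circ\psi_i$. For each $i$, this is a family on $\T$ with the same double cover. The extension creates new jumps only on two circles, whose $F_i^-$-length is at most $C/N$. By \eqref{eq-frozen},
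\begin{equation}\label{eq-cut}
\sum_iL_{F_i^-}(u_x^i)\leqslant L_F(u_x)+CN.
\end{equation}
Set $p_i=\lfloor p|K_i^-|/\Sigma_N^-\rfloor$, so that $\sum p_i\leqslant p$. We claim that
\begin{equation}\label{eq-claim}
\sup_x\sum_iL_{F_i^-}(u_x^i)\geqslant\sum_ic_{p_i}(K_i^-).
\end{equation}
If not, there is $\eta>0$ such that the sets
\[
A_i=\{x:\ L_{F_i^-}(u_x^i)\leqslant c_{p_i}(K_i^-)-\eta\}
\]
cover $X$. When $p_i=0$, the set $A_i$ is empty, because $c_0=0$. When $p_i\geqslant1$, Theorem \ref{thm-constant} provides an open neighbourhood of $A_i$ on which $w^{p_i}=0$. Lemma \ref{lem-LS} then gives $w^p=0$, a contradiction.

By Lemma \ref{lem-count} (i),
\[
c_{p_i}(K_i^-)\geqslant\sqrt{(p_i+1)|K_i^-|}-\frac CN\geqslant|K_i^-|\sqrt{p/\Sigma_N^-}-\frac CN.
\]
Sum over $i$, and combine the result with \eqref{eq-cut} and \eqref{eq-claim}.
\end{proof}

\begin{lemma}\label{lem-upper}
There is a $p$-sweepout of $M$ with no concentration of mass such that $L_F(u_x)\leqslant\sqrt{p\,\Sigma_N^+}+CN$ for all $x$.
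\end{lemma}
\begin{proof}
For each $i$, let $E_0^i\subset E_1^i\subset\cdots$ be the spaces which Lemma \ref{lem-count} (ii) associates with $K_i^+$. Identify their unit spheres with $S^0\subset S^1\subset\cdots$. Lemma \ref{lem-diagonal} yields odd continuous maps
\[
f_i:S^p\to E_p^i\setminus\{0\},\qquad1\leqslant i\leqslant n,
\]
with the following property. For each $x$ there are integers $q_i\geqslant0$ with $\sum q_i\leqslant p$ and $f_i(x)\in E^i_{q_i}$.

Define $u_x=(\sgn f_i(x))\circ\psi_i^{-1}$ on $Q_i$. Its jump set lies in the union of the cell boundaries and the jump sets inside the cells. By Lemma \ref{lem-trig}, this is a family with no concentration of mass. It is parametrised by $\R P^p$ with its standard double cover, so it is a $p$-sweepout. Using \eqref{eq-frozen}, Lemma \ref{lem-count} (ii) and the Cauchy--Schwarz inequality, we get
\[
L_F(u_x)\leqslant\sum_i\Big(\sqrt{(q_i+1)|K_i^+|}+\frac CN\Big)+CN\leqslant\sqrt{(p+n)\Sigma_N^+}+CN.
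\]
It remains to note that $n\,\Sigma_N^+\leqslant CN^2$.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Symplectic volume does not depend on coordinates, so
\[
\vol(D^*M)=\sum_i\int_{(0,1)^2}|K_i(y)|\,dy.
\]
On each of the original quadrilaterals, the contribution to $\Sigma_N^\pm$ is the integral of the step function equal to $|NK_i^\pm|$ on the $i$-th small square. These step functions are uniformly bounded. Consider a point where $F$ is continuous and which lies on no cell boundary for any $N$. At such a point the sets $NK_i^\pm$ converge to the dual unit ball of $F$, written in the coordinates of the quadrilateral. Almost every point is of this kind. By dominated convergence,
\[
\Sigma_N^\pm\to\vol(D^*M),\qquad N\to\infty.
\]
Divide the inequalities of Theorem \ref{thm-patch} by $\sqrt p$. Letting first $p\to\infty$ and then $N\to\infty$ proves the first assertion.

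If $F$ is H\"older continuous with exponent $s$, then $K_i^+\subset(1+CN^{-s})K_i^-$. Hence $|\Sigma_N^\pm-\vol(D^*M)|\leqslant CN^{-s}$, and Theorem \ref{thm-patch} gives
\[
\big|\omega_p(M,F)-\sqrt{p\,\vol(D^*M)}\big|\leqslant C\big(\sqrt p\,N^{-s}+N\big).
\]
The second assertion follows on taking $N=\lceil p^{1/(2+2s)}\rceil$.
\end{proof}

\appendix

\section{Computations for lattice polygons}\label{app}

Let $Q=[-\frac12,\frac12]^2$. In Section \ref{sec-variable}, the following lemma is applied with $\rho=1/(CN)$ and $|K|\leqslant C/N^2$, so that the error $|K|/\rho$ is at most $C/N$.

\begin{lemma}\label{lem-count}
Let $F$ be a norm whose dual unit ball $K$ contains $\rho Q$.
\begin{enumerate}[{\rm (i)}]
\item For every $q\geqslant0$, we have $c_q(K)\geqslant\sqrt{(q+1)|K|}-|K|/\rho$.
\item There are spaces $E_0\subset E_1\subset\cdots$ of real trigonometric polynomials with $\dim E_q=q+1$ such that
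\[
L_F(\sgn f)\leqslant\sqrt{(q+1)|K|}+|K|/\rho,\qquad0\neq f\in E_q.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $\#\Delta\geqslant q+1$. The unit squares centred at the lattice points of $\Delta$ lie in $\Delta+\rho^{-1}K$. By Minkowski's inequality,
\[
(q+1)|K|\leqslant|\Delta+\rho^{-1}K|\,|K|\leqslant V(\Delta+\rho^{-1}K,K)^2=\big(V(\Delta,K)+|K|/\rho\big)^2.
\]

(ii) List the pairs $\pm\xi_1,\pm\xi_2,\dots$ of nonzero lattice points in increasing order of the norm whose unit ball is $K$. Let $E_q$ be spanned by the first $q+1$ terms of the sequence
\[
1,\ \cos2\pi\langle\xi_1,y\rangle,\ \sin2\pi\langle\xi_1,y\rangle,\ \cos2\pi\langle\xi_2,y\rangle,\ \dots
\]
Put $r=\sqrt{(q+1)/|K|}$. A lattice point nearest to a point of $rK$ belongs to $(r+\rho^{-1})K$. So the unit squares centred at the lattice points of $(r+\rho^{-1})K$ cover $rK$, and there are at least $r^2|K|=q+1$ of them. Their centres form a symmetric set, consisting of $0$ and an initial part of our list. Hence all frequencies occurring in $E_q$ lie in $(r+\rho^{-1})K$. Lemma \ref{lem-trig} now gives
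\[
L_F(\sgn f)\leqslant V\big((r+\rho^{-1})K,K\big)=(r+\rho^{-1})|K|,
\]
which is the required bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{BS} M.~Sh.~Birman and M.~Z.~Solomyak, Asymptotic behavior of the spectrum of pseudodifferential operators with anisotropically homogeneous symbols, \emph{Vestnik Leningrad. Univ.} (1977), no.~13, 13--21.

\bibitem{CM} O.~Chodosh and C.~Mantoulidis, The $p$-widths of a surface, \emph{Publ. Math. IH\'ES} 137 (2023), 245--342.

\bibitem{CD} M.~Cossarini and P.~Dehornoy, Intersection norms on surfaces and Birkhoff sections for geodesic flows, arXiv:1604.06688.

\bibitem{DH} A.~De Rosa and A.~Halavati, The anisotropic Weyl law and Grassmannian equidistribution, arXiv:2610.18599.

\bibitem{Gr88} M.~Gromov, Dimension, nonlinear spectra and width, in \emph{Geometric aspects of functional analysis}, Lecture Notes in Math. 1317, Springer, 1988, 132--184.

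\bibitem{Gr03} M.~Gromov, Isoperimetry of waists and concentration of maps, \emph{Geom. Funct. Anal.} 13 (2003), 178--215.

\bibitem{Guth} L.~Guth, Minimax problems related to cup powers and Steenrod squares, \emph{Geom. Funct. Anal.} 18 (2009), 1917--1987.

\bibitem{GL} L.~Guth and Y.~Liokumovich, Parametric inequalities and Weyl law for the volume spectrum, arXiv:2202.11805.

\bibitem{Hut} M.~Hutchings, Quantitative embedded contact homology, \emph{J. Differential Geom.} 88 (2011), 231--266.

\bibitem{LMN} Y.~Liokumovich, F.~C.~Marques and A.~Neves, Weyl law for the volume spectrum, \emph{Ann. of Math.} 187 (2018), 933--961.

\bibitem{LMSZ} S.~Liu, E.~McDonald, F.~Sukochev and D.~Zanin, Weyl asymptotic formulas in the nilpotent Lie group setting, arXiv:2605.09306.

\bibitem{LW} Y.~Liu and J.~Wei, Classification of finite Morse index solutions to the elliptic sine-Gordon equation in the plane, \emph{Rev. Mat. Iberoam.} 38 (2022), 355--432.

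\bibitem{Schn} R.~Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{Sch} A.~Schrijver, Graphs on the torus and geometry of numbers, \emph{J. Combin. Theory Ser. B} 58 (1993), 147--158.

\bibitem{Staffa} B.~Staffa, Weyl law for 1-cycles, arXiv:2410.23192.

\bibitem{Sun} A.~Sun, Widths of two-dimensional tori and their finite quotients, arXiv:2611.41775.

\bibitem{Th} W.~P.~Thurston, A norm for the homology of 3-manifolds, \emph{Mem. Amer. Math. Soc.} 59 (1986), no.~339, 99--130.

\bibitem{HC} \emph{Weyl law for the $p$-width of $k$-cycles}, preprint, arXiv:2612.08553.

\end{thebibliography}

\end{document}
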